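\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Theo}{Theorem}
\newtheorem{Lem}{Lemma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fS}{\mathfrak S}

\begin{document}
\title{The equation $\omega(n)=\omega(n+1)=k$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We give an asymptotic formula for the number of $n\le x$ such that $n$ and $n+1$ both have exactly $k$ distinct prime factors. It holds whenever $k=O(\log\log x)$ tends to infinity, however slowly. For every fixed $k\ge14$ we show that this number has the conjectured order $x(\log\log x)^{2k-3}(\log x)^{-2}$.
\end{abstract}
\maketitle

Our aim is a Sathe--Selberg theorem for two consecutive integers. Let $N_{k,l}(x)$ count the $n\le x$ with $\omega(n)=k$ and $\omega(n+1)=l$. Write $L=\log x$, $L_2=\log\log x$, $r=(k-1)/L_2$, $s=(l-1)/L_2$, and
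\begin{gather*}
\fS(\zeta)=\prod_p\Big(1+\frac{\zeta-2}{p}\Big)\Big(1-\frac1p\Big)^{\zeta-2},\\
M_{k,l}(x)=\frac{\fS(r+s)}{\Gamma(r+1)\Gamma(s+1)}\cdot\frac{x}{L^2}\cdot\frac{L_2^{k+l-2}}{(k-1)!\,(l-1)!}.
\end{gather*}

\begin{Theo}
Fix $R\ge2$. There is a constant $c>0$ such that for all large $x$, uniformly for $2\le k,l\le RL_2$ with $k/R\le l\le Rk$,
\[
N_{k,l}(x)=\big(1+O(e^{-ck}+1/L_2)\big)M_{k,l}(x).
\]
If moreover $k,l\ge14$, then $N_{k,l}(x)\asymp M_{k,l}(x)$. In particular, for every fixed $k\ge14$,
\[
\#\{n\le x:\ \omega(n)=\omega(n+1)=k\}\asymp\frac{x(\log\log x)^{2k-3}}{(\log x)^2}.
\]
\end{Theo}

Schlage-Puchta \cite{SP} showed that $\omega(n)=\omega(n+1)$ has infinitely many solutions. Goldston, Graham, Pintz and Y\i ld\i r\i m \cite{GGPY} showed that the common value can be any $k\ge3$, by a sieve argument which does not give the expected number of solutions. Upper bounds for $N_{k,l}(x)$ are due to Goudout \cite{Gou} and Tenenbaum \cite{Ten}. Tao and Ter\"av\"ainen \cite{TT} proved the conjecture of Erd\H os, Pomerance and S\'ark\"ozy that $\sum_kN_{k,k}(x)\sim x/(2\sqrt{\pi L_2})$, for $x$ in a set of logarithmic density one. For such a set of $x$, Andreevski \cite{And} found the asymptotics of $N_{k,l}(x)$ when $k$ and $l$ are close to $L_2$. Theorem~1 has no exceptional $x$, and it reaches down to bounded $k$, where the solutions are almost as sparse as prime twins. One expects $N_{k,k}(x)\sim M_{k,k}(x)$ for each fixed $k\ge2$ as well. We do not prove this, and we obtain no lower bound for $k\le13$.

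The main tool is a bilinear estimate for integers with several small prime factors. Estimates of this kind, saving any power of $L$, were found by OpenAI \cite{O1,O2} and developed by L\"u, Wang and Wu \cite{LWW} and by Lichtman \cite{Li}. They build on the divisibility graphs of Helfgott and Radziwi\l\l{} \cite{HR} and Pilatte \cite{Pi}. From these works we take the idea of multiplying the equation by many auxiliary primes, the opening use of Cauchy's inequality, and the observation that a large prime determines the choice of the small ones. The sorting of integers by the first intervals which contain a prime factor follows \cite{Li}, and the major arcs are treated as by Matom\"aki and Radziwi\l\l{} \cite{MR}. We replace the enumeration of closed walks by the matrix Bernstein inequality. This gives a short proof, independent of the papers just named, and an explicit saving, from which the number 14 comes.

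An estimate involving $L^{-C}$ is meant for every fixed $C$, with an implied constant depending on $C$. A \emph{block} is the set of primes in an interval $(P,2P]$, where $P$ is a power of 2. We write $\|F\|^2=\sum|F(m)|^2$, $\widetilde F(t)=\sum F(m)m^{it}$ and $\widehat F(\alpha)=\sum F(m)e^{2\pi im\alpha}$. We may assume that $x$ is an integer.

\begin{Theo}
Fix $K\ge10$, $\eta>0$ and $h=\pm1$. Let $\cP_1,\dots,\cP_K,\cB$ be distinct blocks in $[\exp(L^\eta),\exp(L^{0.001})]$, with left endpoints $P_1,\dots,P_K,B$. Put $A=P_1\cdots P_K$ and $\cA=\{p_1\cdots p_K:p_i\in\cP_i\}$, and assume $B\ge A^3$. Let $F$ and $G$ be bounded functions supported on $[1,3x/A]$ and $[1,3x/B]$, where $F(m)=0$ if $m$ has a prime factor in some $\cP_i$. Suppose that
\begin{equation}\label{hyp}
\sum_{t\in\cT}\Big|\sum_{m\equiv\nu\ (q)}F(m)m^{it}\Big|^2\ll (x/A)^2L^{-C}
\end{equation}
for all $\nu$, all $q\le L^C$, and all sets $\cT\subset[-x^{3/2},x^{3/2}]$ of at most $x^{1/10}$ points at mutual distance at least $1$. Then $f=1_\cA*F$ satisfies, uniformly in $x'$,
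\[
\sum_{b\in\cB}\sum_{m\le x'/b}G(m)f(bm-h)\ll (AB)^{1/2}\|F\|\,\|G\|\,L^{-K/9}+xL^{-C}.
\]
\end{Theo}

We first deduce Theorem 1. The plan is to replace the condition $\omega(n)=k$ by a weight which sees only the small prime factors of $n$.

Let $K\ge10$ be fixed, and put $\eta=1/(2000(K+1))$, $y=\exp(L^{0.9})$ and $U=L^{0.1}$. Let $I_0$ be the union of the blocks in $[\exp(L^{0.7}),\exp(L^{0.8})]$. For $1\le i\le K+1$ let $I_i$ be the union of the blocks in $[\exp(L^{(2i-1)\eta}),\exp(L^{2i\eta})]$. Call $n$ \emph{typical} if each of $I_0,\dots,I_{K+1}$ has a block containing exactly one prime factor of $n$, counted with multiplicity. Let $\vartheta$ be the indicator of the typical integers.

Write $n=uv$, where the prime factors of $u$ are $\le y$ and those of $v$ are $>y$, and similarly $n+1=u'v'$. We often use the standard consequence of Rankin's trick that $\sum1/u\ll L^{-C}$, summed over all such $u>\exp(L^{0.94})$. For $j\ge1$ put
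\[
\sigma_j(t)=\frac1{j!}\int_{\substack{t_1+\dots+t_j=t\\ t_1,\dots,t_j\ge1}}\frac{dt_1\cdots dt_{j-1}}{t_1\cdots t_j},\qquad \sigma(z,t)=\sum_{j\ge1}\sigma_j(t)z^j,
\]
so that $\sigma_1(t)=1/t$ for $t\ge1$, and put $\sigma_j=0$ for $j\le0$. With $V=\prod_{p\le y}(1-1/p)$ define
\[
f_k(n)=1_{\omega(n)=k},\qquad f_k^\sharp(n)=\frac{1}{V\log y}\,\sigma_{k-\omega(u)}\Big(\frac{\log v}{\log y}\Big).
\]

\begin{Lem}
For $|z|\le R$ and $t\ge1$ we have $|\sigma(z,t)|\le|z|t^{|z|-1}$ and
\[
\sigma(z,t)=e^{-\gamma z}t^{z-1}/\Gamma(z)+O(t^{|z|-3/2}).
\]
In particular $0\le\sigma_j\le1$ and $0\le f_k^\sharp\ll1$.
\end{Lem}

\begin{proof}
Multiplying the integrand by $t=\sum t_i$ gives $t\sigma(z,t)=zS(t-1)$, where $S(t)=1+\int_0^t\sigma(z,t')\,dt'$. For $z>0$ this implies $S'\le zS/t$, so $S(t)\le t^z$. The first bound follows, since $\sigma_j\ge0$.

For $t>2$ we have $(t\sigma)'=z\sigma(z,t-1)$. Hence $\sigma'\ll t^{|z|-2}$, and for $t>3$
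\[
(t^{1-z}\sigma)'=zt^{-z}\big(\sigma(z,t-1)-\sigma(z,t)\big)\ll t^{|z|-\Re z-2}.
\]
If $|z|-\Re z\ge1/2$, integration shows that $\sigma\ll t^{|z|-3/2}$, which suffices. Otherwise it gives $\sigma=c(z)t^{z-1}+O(t^{|z|-2})$ with $c(z)$ analytic. For $z>0$ and $\epsilon\to0^+$ we have
\[
1+\int_0^\infty\sigma(z,t)e^{-\epsilon t}\,dt=\exp\Big(z\int_1^\infty e^{-\epsilon t}\frac{dt}t\Big)\sim(e^\gamma\epsilon)^{-z},
\]
and therefore $c(z)=e^{-\gamma z}/\Gamma(z)$.
\end{proof}

\begin{Lem}
Let $|w|\le1$. Uniformly in $j$, $\nu$, $q\le L^C$ and $x^{0.9}\le X\le3x$,
\[
\sum_{n\le X,\ n\equiv\nu\ (q)}w(u)\big(f_j(n)-f_j^\sharp(n)\big)\ll XL^{-C}.
\]
\end{Lem}

\begin{proof}
We may discard $u>x^{1/2}$ and fix $u$. It then suffices to show, for $j\ge1$, $X\ge x^{0.4}$ and $(\nu,q)=1$, that the sums of $f_j(v)$ and of $f_j^\sharp(v)$ over $v\le X$, $v\equiv\nu\ (q)$ both equal
\[
\frac1{\varphi(q)\log y}\int_1^X\sigma_j\Big(\frac{\log v}{\log y}\Big)dv+O(XL^{-C}).
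\]
For $f_j^\sharp$ this follows from the fundamental lemma of the sieve and partial summation. Indeed, $t\sigma_j(t)$ is nondecreasing, so $\sigma_j$ has variation $O(L_2)$ on $[1,2U]$.

For $f_j$ let $\chi$ be a character modulo $q$. On $(\log y,\log3x]$ compare the measure having mass $\chi(p)/p$ at $\log p$ with the measure $1_{\chi=\chi_0}\,dt/t$. Both have total variation at most $L_2$. By the Siegel--Walfisz theorem their distribution functions differ by $O(L^{-C})$. Replacing one factor at a time, we see that their $j$-fold convolutions, divided by $j!$, have distribution functions differing by $O(L^{-C}L_2^{j-1}/(j-1)!)=O(L^{1-C})$. Now use partial summation, noting that the non-squarefree $v$ contribute $O(X/y)$.
\end{proof}

\begin{Lem}
We have
\[
\sum_{n\le x}\vartheta(n)\vartheta(n+1)\big(f_k(n)f_l(n+1)-f_k^\sharp(n)f_l^\sharp(n+1)\big)\ll xL^{-K/10}.
\]
If $K=10$ and $k,l$ are bounded, the sum is $O(xL^{-2.05})$.
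\end{Lem}

\begin{proof}
The bracket equals $(f_k-f_k^\sharp)(n)f_l(n+1)+f_k^\sharp(n)(f_l-f_l^\sharp)(n+1)$. We treat the first term with $h=1$. The second is treated in the same way with $h=-1$, the roles of $n$ and $n+1$ being exchanged.

Fix, for $1\le i\le K$, the first block $\cP_i\subset I_i$ containing exactly one prime factor of $n$. Fix also the first block $\cB\subset I_{K+1}$ containing exactly one prime factor of $n+1$. There are $O(L^{(K+1)/1000})$ choices, and $B\ge A^3$. The part of $\vartheta f_l$ belonging to $\cB$ has the form $1_\cB*G$ with $G$ bounded, and we may truncate $G$ at $3x/B$. On $[1,x+1]$, the part of $\vartheta(f_k-f_k^\sharp)$ belonging to $\cP_1,\dots,\cP_K$ is $1_\cA*F$, where
\[
F=\sum_{\cC}1_\cC*F_\cC,\qquad F_\cC(n)=w_\cC(u)\big(f_{k-K-1}-f^\sharp_{k-K-1}\big)(n)\,1_{n\le X}.
\]
Here $\cC\subset(P,2P]$ runs over the blocks of $I_0$, and $X=(x+1)/(AP)$. The factor $w_\cC(u)\in\{0,1\}$ requires three things: $u$ has no prime factor in $\cC,\cP_1,\dots,\cP_K$; no earlier block of the respective $I_i$ contains exactly one prime factor of $u$; and some block of $I_{K+1}$ does. At most one term contributes to $F(m)$, so $F$ is bounded.

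To check \eqref{hyp}, we fix $\cC$ and restrict both $1_\cC$ and $F_\cC$ to residue classes modulo $q$. This costs a fixed power of $L$. Let $W$ be a large fixed power of $L$. The points $|t|\le W$ are dealt with by Lemma~2 and partial summation, which give $\widetilde F_\cC(t)\ll XL^{-C}$. For $W<|t|\le x^{3/2}$, the Vinogradov--Korobov zero-free region for Dirichlet $L$-functions gives $\widetilde{1_\cC}(t)\ll P/W$, because $P\ge\exp(L^{0.7})/2$. The Hal\'asz--Montgomery inequality \cite[Theorem 9.6]{IK} gives
\[
\sum_{t\in\cT}|\widetilde F_\cC(t)|^2\ll(X+|\cT|x^{3/4})XL\ll X^2L.
\]
This proves \eqref{hyp}.

Since $(AB)^{1/2}\|F\|\|G\|\ll x$, Theorem~2 gives the first claim. If $k$ and $l$ are bounded, then $|F|$ and $|G|$ are at most $f_j+f_j^\sharp$ for suitable bounded $j$. The Hardy--Ramanujan inequality and Lemma~2 then give $(AB)^{1/2}\|F\|\|G\|\ll xL_2^{O(1)}/L$. The second claim follows, as $1+10/9-0.011>2.05$.
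\end{proof}

The factor at $p=2$ shows that $\fS(\zeta)\asymp\zeta$ for $0<\zeta\le2R$. Hence, by Stirling's formula,
\begin{equation}\label{size}
M:=M_{k,l}(x)\asymp x(r+s)r^{1-k}s^{1-l}L^{r+s-2}(kl)^{-1/2}.
\end{equation}
We choose $K=K(R)$ so large that $xL^{-K/10}\ll M/L$.

Next we remove $\vartheta$ from Lemma~3. Let $\cE$ be the set of $n\le x+1$ for which $v<x\exp(-L^{0.95})$ or $v$ is not squarefree. Then $|\cE|\ll xL^{-C}$. Outside $\cE$, both $f_k(n)$ and $f_k^\sharp(n)$ are
\[
\ll\kappa\, r^{1-k}\,r^{1_{2\mid n}}\prod_{p\mid n,\ p>2}g(p),
\]
for suitable $\kappa$ and $g$ such that $0\le g\le R$, $g(p)=r$ for $2<p\le y$, and $\kappa\exp\sum_{2<p\le x}(g(p)-1)/p\ll kL^{r-1}$. For $f_k^\sharp$ this follows from $\sigma_j(t)\le r^{-j}\sigma(r,t)$ and Lemma~1, with $\kappa=U^{r-1}$ and $g(p)=1$ for $p>y$. For $f_k$ take $\kappa=1$, $g(p)=r$ for $p\le x^{1/(2k)}$, and $g(p)=\max(r,1)$ for larger $p$; note that $v$ has a prime factor above $x^{1/(2k)}$ if $\omega(n)=k$. The same holds for $l$ and $s$. As exactly one of $n$ and $n+1$ is even, the prime 2 contributes at most $r+s$ to the product of two such bounds.

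We use the Nair--Tenenbaum bound \cite{NT,Hen} in the following form. If $g_1,g_2$ are multiplicative, $0\le g_i(p^\nu)=g_i(p)\le R$, and $e$ is 1 or a product of two odd primes $\le y$, then
\[
\sum_{n\le x,\ e\mid n}g_1(n)g_2(n+1)\ll\frac xe\exp\sum_{p\le x}\frac{g_1(p)+g_2(p)-2}p,
\]
and likewise with the condition $e\mid n+1$.

An integer which is not typical either has no prime factor in some $I_i$, or has two prime factors in one block of some $I_i$. In the first case we may put $g(p)=0$ on $I_i$. This saves a factor $O(e^{-\eta k})$ or $O(e^{-\eta l})$, since $\sum_{p\in I_i}1/p\ge\eta L_2-O(1)$. In the second case we take $e$ to be the product of the two primes, and $\sum1/e\ll L^{-\eta}$. By \eqref{size}, the terms with $\vartheta(n)\vartheta(n+1)=0$ therefore contribute
\[
\ll(kl)^{3/2}(e^{-\eta k}+e^{-\eta l}+L^{-\eta})M\ll e^{-ck}M
\]
to each of $\sum f_k(n)f_l(n+1)$ and $\sum f_k^\sharp(n)f_l^\sharp(n+1)$. Thus
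\begin{equation}\label{model}
N_{k,l}(x)=\sum_{\substack{n\le x\\ n,n+1\notin\cE}}f_k^\sharp(n)f_l^\sharp(n+1)+O\big((e^{-ck}+1/L)M\big).
\end{equation}

We evaluate this sum by Selberg's method \cite{Sel}. Let $|z|=r$ and $|w|=s$. For $n\notin\cE$, Lemma~1 and Mertens' theorem give
\[
\sum_jf_j^\sharp(n)z^j=z^{\omega(u)}\Big(\frac{e^{\gamma(1-z)}U^{z-1}}{\Gamma(z)}+O(U^{r-1}L^{-1/20})\Big).
\]
Expanding $z^{\omega(u)}=\sum_{d\mid u}\mu^2(d)(z-1)^{\omega(d)}$, and similarly for $w$, we find
\[
\sum_{\substack{n\le x\\ n,n+1\notin\cE}}z^{\omega(u)}w^{\omega(u')}=x\prod_{p\le y}\Big(1+\frac{z+w-2}p\Big)+O(xL^{-C}).
\]
Here the set $\cE$ and the divisors exceeding $x^{1/4}$ are negligible by Cauchy's inequality and Rankin's trick. Put $\Xi(z,w)=\fS(z+w)/(\Gamma(z+1)\Gamma(w+1))$, which is an entire function. By Mertens' theorem again, the sum in \eqref{model} is the coefficient of $z^kw^l$ in a polynomial which on our circles equals
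\[
xL^{z+w-2}zw\,\Xi(z,w)+O(xL^{r+s-2-1/20}).
\]
In Cauchy's formula the error term contributes $O(M/L_2)$. Expand $\Xi$ at $(r,s)$. The constant term gives $M$. The linear terms give nothing, since $(z-r)e^{L_2z}$ has no term in $z^{k-1}$. The remainder is $O(|z-r|^2+|w-s|^2)$, and on $|z|=r$
\[
\int|z-r|^j\,|e^{L_2z}z^{-k}\,dz|\ll\Big(\frac{r^2}k\Big)^{j/2}\frac{L_2^{k-1}}{(k-1)!}\qquad(j=0,2).
\]
Since $r^2/k+s^2/l\ll\Xi(r,s)/L_2$, the remainder also contributes $O(M/L_2)$. This proves the first assertion of Theorem~1.

That assertion implies $N_{k,l}(x)\ll M$, and also $N_{k,l}(x)\gg M$ once $k$ is large. So let $k,l\ge14$ be bounded, whence $M\asymp xL_2^{k+l-3}/L^2$, and now take $K=10$. Consider coprime squarefree $u,u'$ with $\omega(u)=k-1$, $\omega(u')=l-1$ and $2\mid u$, each having exactly one prime factor in each of the twelve sets $I_0,\dots,I_{11}$. This is possible because $k-2\ge12$, and by Mertens' theorem $\sum1/(uu')\gg L_2^{k+l-3}$. By the fundamental lemma, each pair $u,u'$ belongs to $\gg x/(uu'\log^2y)$ integers $n\in(x/2,x]$. For these, $n$ and $n+1$ are typical and $f_k^\sharp(n)f_l^\sharp(n+1)\gg(\log y)^2/L^2$. Hence $\sum\vartheta(n)\vartheta(n+1)f_k^\sharp(n)f_l^\sharp(n+1)\gg M$, and the second part of Lemma~3 gives $N_{k,l}(x)\gg M$. Theorem~1 follows.

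We note that $M_{k,k}(x)=x(e^{-L_2}L_2^{k-1}/(k-1)!)^2(1+O(|r-1|))$, and that only $O(x/L)$ integers up to $x$ have $\omega(n)>3L_2$. Summing over $k$ therefore gives $\sum_kN_{k,k}(x)=x/(2\sqrt{\pi L_2})+O(x/L_2)$ for all $x$.

\medskip
We turn to the proof of Theorem~2, in which the letters $r,s,u,U,M$ and $N$ take new meanings. Put
\[
\Lambda=L^{0.001},\qquad J=\lfloor L^{0.995}\rfloor,\qquad\Delta=J^K,\qquad H=B^{J+1},\qquad\lambda=L^{1/2}\Delta^{3/2}\Lambda.
\]
Note that $f$ is bounded, since an integer has at most one representation $am$ with $a\in\cA$ and $F(m)\ne0$.

We remove the condition $b\le x'/m$ by completing the sum over $b$. This costs a factor $O(\log B)=O(\Lambda)$ and introduces coefficients $\beta_b$ of modulus 1. By Cauchy's inequality we must then bound $\sum_m|\sum_b\beta_bf(bm-h)|^2$. The diagonal terms contribute $O(xL)$. Putting $M=bb'm$, we see that the other terms sum to
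\[
\sum_{b\ne b'}\sum_M\Phi_b(M)\overline{\Phi_{b'}(M)},\qquad\Phi_b(M)=\overline{\beta_b}\,1_{b\mid M}\,f(M/b-h).
\]
This is four times the average, over all partitions $\cB=\cB_1\cup\cB_2$, of
\[
Q=\sum_M\Phi(M)\overline{\Phi'(M)},\qquad\Phi=\sum_{b\in\cB_1}\Phi_b,\qquad\Phi'=\sum_{b\in\cB_2}\Phi_b.
\]
We shall prove that for each partition
\begin{equation}\label{Q}
Q\ll AB\|F\|^2\lambda^{1/2}\Delta^{-1}+xBL^{-C}.
\end{equation}
This implies Theorem~2, because $\|G\|^2\ll x/B$ and, for $K\ge10$,
\[
\Lambda(\lambda^{1/2}\Delta^{-1})^{1/2}=\Lambda(L\Lambda^2/\Delta)^{1/8}\ll L^{-K/9}.
\]
The functions $\Phi$ and $\Phi'$ are $O(L)$ and are supported on $1\le M\ll xB$. Also $\|\Phi\|^2\le LAB\|F\|^2$.

Let $\cS$ be the set of products of $J$ distinct primes from each $\cP_i$. Let $\cD$ be defined in the same way with $J-1$ in place of $J$. Each $s\in\cS$ has exactly $\Delta$ divisors in $\cA$, and $|\cS|\Delta\le|\cD|A$. Let $\cR$ be the set of integers with no prime factor in $\bigcup\cP_i$, and let $\cN=\{rs:r\in\cR,\ s\in\cS\}$. An element of $\cN$ determines $r$ and $s$.

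For $b\in\cB$ we define a matrix $X_b$ with columns indexed by $\cN$ and rows indexed by the pairs $(Md,d)$, where $M\in\mathbb Z$ and $d\in\cD$. In the column $N=rs$ it has, for each factorization $s=ad$ with $a\in\cA$, an entry 1 in the row
\[
(N+hbd,\ d),\qquad\text{that is, with }M=ar+hb.
\]
All other entries are 0. Each column has $\Delta$ ones. Each row has at most one, since $M-hb=ar$ determines $a$ and $r$. Hence $\|X_b\|^2\le\Delta$.

Let $\pi_b$ be the diagonal projection onto the $N\in\cN$ divisible by $b$. Let $Y$ be obtained by placing the matrices $X_b\pi_b$, $b\in\cB_1$, side by side, and replacing by zero each row in which $M$ has more than $\Lambda$ prime factors from $\cB_1$. Its columns are indexed by pairs $(b,N)$. An entry of $X_b\pi_b$ is nonzero only if $b\mid M$, so each row of $Y$ has at most $\Lambda$ ones. Thus $\|Y\|^2\le\Delta\Lambda$.

For $b'\in\cB_2$ put $Z_{b'}=X_{b'}^*Y$. Then $\|Z_{b'}\|^2\le\Delta^2\Lambda$. The point of the construction is the much better bound
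\begin{equation}\label{key}
\|\pi_{b'}Z_{b'}\|^2\le\Delta\Lambda.
\end{equation}
To see this, note that the row sums of $\pi_{b'}Z_{b'}$ are at most $\Delta\Lambda$. An entry in the column $(b,rs)$ comes from a divisor $a\in\cA$ of $s$ with $b'\mid ar+hb$. As $b'\ne b$, this congruence determines $a$ modulo $b'$, and hence determines $a$, because $a<b'$. So the column sums are at most 1, and Schur's test gives \eqref{key}. We now show that $\pi_{b'}$ may be replaced by its mean value, that is, we bound
\[
E=\sum_{b'\in\cB_2}Z_{b'}^*\Big(\pi_{b'}-\frac1{b'}\Big)Z_{b'}.
\]

\begin{Lem}
If the vector $u$ has bounded entries and is supported on the $(b,N)$ with $0<N\le xH$, then $\langle Eu,u\rangle\ll\lambda\|u\|^2+x$.
\end{Lem}

\begin{proof}
Let $E(N_0)$ be the restriction of $E$ to the indices with $N_0<N\le N_0+2H$. We regard it as a symmetric matrix indexed by $\cB_1\times\{1,\dots,2H\}$, with zeros where $N\notin\cN$. Its dimension is at most $H^2$. It depends only on $N_0$ modulo $q_0=\prod p^2$, where $p$ runs over our $K+1$ blocks. Put $\ell=\lceil\log H\rceil\ll L^{0.996}$.

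First let $N_0$ be uniformly distributed modulo $q_0$, and condition on its residues at all primes outside $\cB_2$. This fixes the translated matrices $Z_{b'}$. The translated $\pi_{b'}$ are independent and have mean $1/b'$. So $E(N_0)$ is a sum of independent symmetric matrices $E_{b'}$ of mean zero. By \eqref{key} we have $\|E_{b'}\|\le\Delta\Lambda$ and
\[
\Big\|\sum_{b'}\mathbb E\,E_{b'}^2\Big\|\le\Delta\Lambda\sum_{b'}\frac{\|Z_{b'}\|^2}{b'}\le\Delta^3\Lambda^2.
\]
The matrix Bernstein inequality \cite[Theorem 1.4]{Tr} says that a sum of independent symmetric $n\times n$ matrices $E_i$ of mean zero, with $\|E_i\|\le\rho$ and $\|\sum\mathbb E\,E_i^2\|\le\varsigma^2$, has norm at least $\tau$ with probability at most $2n\exp(-\tau^2/(2\varsigma^2+2\rho\tau/3))$. Integrating over $\tau$, we obtain
\begin{equation}\label{trace}
\mathbb E\operatorname{tr}\big(E(N_0)/\lambda\big)^{2\ell}\ll H^4\Big(O\Big(\frac{\ell^{1/2}\Delta^{3/2}\Lambda+\ell\Delta\Lambda}{\lambda}\Big)\Big)^{2\ell}\ll H^{-10}.
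\end{equation}

We claim that \eqref{trace} remains true when $N_0$ is uniformly distributed in $[0,xH)$. Expand the trace as a sum over paths. The starting index and its factor $s$ can be chosen in at most $H^3$ ways. Each step is then specified by $O(1)$ elements of $\cA$ and $\cB$ and a choice between $\pi_{b'}$ and $1/b'$. So there are $H^3B^{O(\ell)}=\exp(O(L^{0.997}))$ terms. Each is a constant of modulus at most 1 times the indicator of an event. This event depends only on which of the numbers $p$ and $p^2$, for $p\mid q_0$, divide which of $m=O(\ell)$ given shifts $N_0+n_1,\dots,N_0+n_m$. It suffices to show that the two probabilities of any such event differ by $O(\exp(-L^{0.998}))$.

Call $p\mid q_0$ active if it divides one of the shifts. A configuration consists of the set of active primes together with the residue of $N_0$ modulo the product $q$ of their squares. It determines the event. Let $t=2\lceil L^{0.998}\rceil$, and consider a configuration with at most $t$ active primes. Detect the absence of further active primes by inclusion--exclusion, truncated after $t$ and after $t+1$ primes. Since $\sum_{p\mid q_0}1/p\le1$, the two probabilities of the configuration differ by
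\[
\ll\frac{m^{t+1}}{q\,(t+1)!}+\frac{B^{O(t)}}x.
\]
There are $B^{O(t)}=x^{o(1)}$ such configurations, and the sum of $1/q$ over them is at most $\prod(1+m/p)\le e^m$. So the sum of these differences is $O(e^{-t})$. The remaining configurations have probability at most $m^t/t!\ll e^{-t}$ modulo $q_0$. Taking complements, they also have probability $O(e^{-t})$ in $[0,xH)$. This proves the claim.

It follows that $\|E(N_0)\|\le\lambda$ for all but $O(xH^{-9})$ integers $N_0\in[0,xH)$. Let $u_i$ be the part of $u$ with $iH<N\le(i+1)H$. As $d\le B^{J-1}$, the matrix $E$ joins only indices whose values of $N$ differ by at most $8B^J\le H$. So $\langle Eu_i,u_j\rangle=0$ unless $|i-j|\le1$. The terms with $\|E(\min(i,j)H)\|\le\lambda$ contribute $O(\lambda\|u\|^2)$ in total. Each of the others contributes $O(H^3)$, since $\|E\|\le H$.
\end{proof}

Once $b'$ has lost its divisibility condition, we can let it run over all integers. The resulting sum is estimated by the next lemma, whose proof we postpone.

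\begin{Lem}
We have
\[
\frac1{|\cS|B}\sum_{s\in\cS}\ \sum_{B<t\le2B}\ \sum_{r\in\mathbb Z}\Big|\sum_{a\in\cA,\ a\mid s}\Phi(ar+ht)\Big|^2\ll\frac{\Delta\|\Phi\|^2+xBL^{-C}}A.
\]
\end{Lem}

We can now prove \eqref{Q}. For $b\in\cB$ define a vector on $\cN$ by
\[
u_b(rs)=\overline{\beta_b}\,1_{b\mid r}\,F(r/b),
\]
and let $u=(u_b)_{b\in\cB_1}$. These vectors are supported on $0<N\le xH$, and
\[
\sum_{b\in\cB}\|u_b\|^2\le|\cS|B\|F\|^2\le\Theta:=|\cD|AB\|F\|^2/\Delta.
\]
Call a quantity negligible if it is $O(|\cD|xBL^{-C})$. Regard $\Phi$ and $\Phi'$ as vectors $\Psi$ and $\Psi'$ on the rows, by $\Psi(Md,d)=\Phi(M)$ and $\Psi'(Md,d)=\Phi'(M)$. Then $\langle\Psi,\Psi'\rangle=|\cD|Q$.

We have $(X_bu_b)(Md,d)=\Phi_b(M)$, unless $d$ has a common factor with the divisor $a\in\cA$ of $M/b-h$. For given $M$ this happens for a proportion $O(LJ/\min|\cP_i|)=O(L^{-C})$ of the $d$. Moreover, only $O(xB/\lfloor\Lambda\rfloor!)$ positive integers $M\ll xB$ have more than $\Lambda$ prime factors from $\cB_1$. Hence $\|Yu-\Psi\|^2$ and $\|\sum_{b'\in\cB_2}X_{b'}u_{b'}-\Psi'\|^2$ are negligible. Therefore, up to a negligible error,
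\[
|\cD|\,|Q|=\Big|\sum_{b'\in\cB_2}\langle\pi_{b'}Z_{b'}u,u_{b'}\rangle\Big|\le\Theta^{1/2}\Big(\langle Eu,u\rangle+\sum_{b'\in\cB_2}\frac{\|X_{b'}^*Yu\|^2}{b'}\Big)^{1/2}.
\]
Up to negligible errors, the first term in the bracket is $O(\lambda\Theta)$ by Lemma~4, and in the second we may replace $Yu$ by $\Psi$. Since $(X_{b'}^*\Psi)(rs)=\sum_{a\mid s}\Phi(ar+hb')$, Lemma~5 bounds the second term by a negligible quantity plus
\[
O(|\cS|\Delta\|\Phi\|^2/A)=O(L\Delta\Theta)=O(\lambda\Theta).
\]
Thus $|\cD|Q\ll\lambda^{1/2}\Theta$ up to a negligible error, which is \eqref{Q}.

It remains to prove Lemma~5. We begin with the major arcs, which is where \eqref{hyp} is used.

\begin{Lem}
Let $W$ be any fixed power of $L$. For $q\le W$ and any integer $\nu$,
\[
\int_{|\xi|\le W/B}|\widehat\Phi(\nu/q+\xi)|^2\,d\xi\ll xBL^{-C}.
\]
\end{Lem}

\begin{proof}
Writing $e(\alpha)=e^{2\pi i\alpha}$, we have
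\[
\widehat\Phi(\alpha)=\sum_{b\in\cB_1}\sum_{a\in\cA}\sum_m\overline{\beta_b}\,F(m)\,e(hb\alpha)\,e(abm\alpha).
\]
Split $a,b,m$ into classes modulo $q$, and split $b$ into intervals $(b_0,b_0+B/W]$. On each piece expand $e(h(b-b_0)\xi)$ into its Taylor series, in which $|(b-b_0)\xi|\le1$. By Minkowski's inequality it suffices to bound $\int_{|\xi|\le W/B}|\widehat g(\xi)|^2d\xi$ for $g=g_1*g_2*F_1$. Here $g_1$ and $g_2$ are arbitrary functions of modulus at most 1 supported on $\cB$ and $\cA$, and $F_1$ is the restriction of $F$ to a class modulo $q$. The function $g$ is $O(L)$ and is supported on $[1,X]$, where $X=2^{K+3}xB$.

Put $H_1=B/(2W)$. By Gallagher's lemma the integral is
\[
\ll H_1^{-2}\int\Big|\sum_{\tau<M\le\tau+H_1}g(M)\Big|^2d\tau.
\]
Let $W_1$ be a large fixed power of $L$, $\delta=H_1/(XW_1)$, and $S(\tau)=\sum_{\tau<M\le\tau e^\delta}g(M)$. The range $\tau\le X/W_1$ contributes $O(XL^2/W_1)$. For larger $\tau$ the inner sum equals
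\[
\int_\tau^{\tau+H_1}S(\tau')\frac{d\tau'}{\delta\tau'}+O(LH_1/W_1),
\]
because only the $M$ within $\delta X$ of an endpoint are weighted differently. By Cauchy's inequality and Plancherel's theorem for the measure $d\tau/\tau$, our integral is
\[
\ll\frac{XL^2}{W_1}+\frac{W_1}X\int_{-\infty}^\infty|\widetilde g_1(t)\widetilde g_2(t)\widetilde F_1(t)|^2\min\big(1,(\delta t)^{-2}\big)\,dt.
\]
So it is enough to show that the last integral is $O(X^2L^{-C})$. Note that $1/\delta\ll xL^{O(1)}$ and $A,B=x^{o(1)}$.

By the mean value theorem for Dirichlet polynomials, the range $|t|>x^{3/2}$ contributes $x^{3/2+o(1)}$. By the same theorem applied to $\widetilde g_2\widetilde F_1$, the $t$ with $|\widetilde g_1(t)|\le B^{0.99}$ contribute $O(B^{1.98}x^2L^{O(1)})$. Now let $\cT$ be a set of the remaining $t$, at mutual distance at least 1. Apply the discrete mean value theorem \cite[Theorem 9.4]{IK} to $\widetilde g_1^{\,j}$ with $j=\lceil3L/(2\log B)\rceil$. The squares of the absolute values of its coefficients sum to at most $j!\,B^j$, so
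\[
|\cT|\ll B^{-1.98j}(2B)^jj!\,B^jL=x^{0.03+o(1)}.
\]
Hence \eqref{hyp} applies, and the remaining $t$ contribute $O((AB)^2(x/A)^2L^{-C})$.
\end{proof}

\begin{proof}[Proof of Lemma 5]
For any function $\phi$, any $a\in\cA$ and any interval $I$ of length at least $A$ we have
\begin{equation}\label{cover}
\sum_{t\in I}\sum_r|\phi(ar+ht)|^2\ll|I|\,\|\phi\|^2/A.
\end{equation}
Expand the square in the lemma, and put
\[
\Sigma(a,a')=\frac1B\sum_{B<t\le2B}\sum_r\Phi(ar+ht)\overline{\Phi(a'r+ht)}.
\]
By \eqref{cover}, the terms with $a=a'$ contribute $O(\Delta\|\Phi\|^2/A)$.

Let $a\ne a'$, let $W$ be a large fixed power of $L$, and put $U=\lfloor B/(AW)\rfloor$. The substitution $(r,t)\mapsto(r+j,t-ha'j)$ leaves $a'r+ht$ unchanged and increases $ar+ht$ by $(a-a')j$. For $1\le j\le U$ it moves the range of $t$ by $O(B/W)$. Averaging over these $j$ and using \eqref{cover}, we obtain
\[
\Sigma(a,a')\ll\frac{\|\Phi\|}A\Big(\|\Phi_{[a-a']}\|+\frac{\|\Phi\|}W\Big),\qquad\Phi_{[n]}(M)=\frac1U\sum_{j\le U}\Phi(M+nj).
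\]

Choose $s\in\cS$ at random, and then two divisors $a,a'\in\cA$ of $s$ independently at random. For $n\ne0$, the probability that $a-a'=n$ is $O(L^{2K}/A)$. Indeed, $(a,a')$ divides $n$, which leaves $O(L^K)$ choices for it. Let $\Pi$ be the product of the $|\cP_i|$ over those $i$ for which $a$ and $a'$ have different prime factors in $\cP_i$. Given $(a,a')$, there are at most $\Pi$ pairs with difference $n$, and each has probability $O(1/(|\cA|\Pi))$. Finally $|\cA|\gg AL^{-K}$.

By Parseval's identity, the mean of $1_{a\ne a'}\|\Phi_{[a-a']}\|^2$ is therefore
\[
\ll L^{2K}\int_0^1|\widehat\Phi(\alpha)|^2\kappa(\alpha)\,d\alpha,\qquad\kappa(\alpha)=\frac1{AU}\sum_{1\le n\le2^KA}\min\Big(U,\frac1{\|n\alpha\|}\Big),
\]
where $\|n\alpha\|$ is the distance to the nearest integer. By Dirichlet's theorem there is a reduced fraction $\nu/q$ with $q\le AU/(WL)$ and $|q\alpha-\nu|\le WL/(AU)$. Vinogradov's estimate gives
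\[
\kappa(\alpha)\ll\frac1{AU}\Big(\frac Aq+1\Big)(U+q\log2q),
\]
which is $O(1/W)$ if $q>W$. If $q\le W$, then $|\alpha-\nu/q|\le W^4/B$, and we use $\kappa(\alpha)\ll1$ and Lemma~6. Since $\|\Phi\|^2\ll xBL^2$ and $\Delta\le L^K$, the terms with $a\ne a'$ contribute $O(xBL^{-C}/A)$, provided $W$ is a sufficiently large power of $L$.
\end{proof}

This completes the proof of Theorem~2, and with it that of Theorem~1.

\end{document}
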